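# Sharp non-uniqueness for the unforced SQG equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compactly supported initial datum from which the inviscid surface quasi-geostrophic (SQG) equation, without force, has a continuum of solutions. They are continuous in time with values in $H^s$ for every $s<2$ and in $C^s$ for every $s<1$. Both thresholds are sharp. The proof also covers the generalized SQG and 2D Euler equations in all supercritical Sobolev spaces. It combines a cascade of unstable three-vortex equilibria with a long-time regularity theorem for concentrated smooth vortices.

## 1. Introduction

For $0\le\alpha\le1$ consider, on $\mathbb R^2$,
$$\partial_t\theta+\operatorname{div}(u\theta)=0,\qquad u=K*\theta,\qquad K(x)=\frac{x^\perp}{|x|^{2+\alpha}}.\tag{1}$$
Up to a constant factor, $u=\nabla^\perp(-\Delta)^{-1+\alpha/2}\theta$. The case $\alpha=1$ is SQG, where the convolution is a principal value. The case $\alpha=0$ is Euler.

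### Previous results

Resnick [19] constructed global weak SQG solutions in $L^\infty_tL^2_x$ in 1995. Their uniqueness has remained open.

* **Uniqueness** is known for nearly Lipschitz solutions, for instance when $\nabla\theta\in L^2_t(BMO\cap L^{p_0})$ (Azzam–Bedrossian [2]).
* **Unforced SQG.** Convex integration gives non-unique solutions of negative regularity (Buckmaster–Shkoller–Vicol [4]). The best result we know is that of Bruè–Jin–Nguyen [3]: non-uniqueness in $C_tL^p(\mathbb T^2)$ for $p=\frac43+10^{-5}$.
* **Forced equations.** Extending work of Vishik [20], Castro–Faraco–Mengual–Solera [5] proved non-uniqueness for (1) *with an external force* in $W^{s,p}$, $s<\alpha+2/p$.
* **Unforced Euler.** Choi [6], Coiculescu [7] and Hou–Qin–Song–Zhang [15] recently proved non-uniqueness with vorticity in $L^p$, $p<\infty$. These theorems concern $\alpha=0$ and Lebesgue spaces.

### The new result

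We obtain the whole range of [5] without force, with one datum for all exponents. For $0<s<1$, $W^{s,\infty}$ means $C^s$.

**Theorem 1.** *Let $0\le\alpha\le1$. There is a continuum of distinct distributional solutions of (1) on $[0,1]\times\mathbb R^2$, all with the same initial datum, such that each solution*

1. *is compactly supported and belongs to $C([0,1];W^{s,p})$ for all $1\le p\le\infty$ and $0\le s<\alpha+2/p$;*
2. *is the limit, in all these spaces, of smooth compactly supported solutions of (1), and so conserves the Hamiltonian and the distribution function of $\theta$;*
3. *is a classical solution, $C^\infty$ in $x$, off the graph of one Lipschitz curve $t\mapsto c_\infty(t)$.*

*Two of these solutions do not agree on any interval $[0,t]$ with $t>0$.*

In particular, SQG solutions in Resnick's class are not unique, since [19] continues our solutions past $t=1$.

For SQG the thresholds $H^2$ and Lipschitz are sharp, by Yudovich's argument. Let $w$ be the difference of two solutions with the same datum, both bounded in $H^2$ or in $H^1\cap W^{1,\infty}$. If $\theta$ is one of them, then for $p\ge2$
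$$\tfrac{d}{dt}\|w\|_2^2\lesssim\|\nabla\theta\|_p\|w\|_{2p/(p-1)}^2\lesssim p\|w\|_2^{2-2/p}.$$
Hence $\|w\|_2^2\le(Ct)^p$, and letting $p\to\infty$ gives $w=0$.

### Method and credit

The starting point is the idea of Donati [10]. Sufficiently concentrated vortices inherit the instability of a point-vortex equilibrium, and amplify a perturbation of size $\kappa$ in time $O(\log(1/\kappa))$. We use his stationary three-vortex configuration at infinitely many scales. The departure of each copy from equilibrium triggers the next larger copy, and the delays are summable.

Inverse error cascades go back to Lorenz [17]. For Euler, cascades of unstable four-patch configurations appear in [6, 15]. Those papers also use a topologically selected quiet solution, a change at the finest scale only, and transmission through second moments.

Their limits rely on conserved Lebesgue norms. No conservation law controls the derivatives in Theorem 1, and smooth SQG solutions are not known to exist globally. Our main new tool is Proposition 2, which keeps each vortex smooth far beyond the logarithmic time scale. It combines a high-order approximate solution, in the spirit of [11, 12, 9], with Arnold's energy [1].

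### Notation

Put $G(x)=(|x|^{-\alpha}-1)/\alpha$, or $G=-\log|x|$ if $\alpha=0$. Write
$$X_\psi=-\nabla^\perp\psi,\qquad\{\psi,f\}=X_\psi\cdot\nabla f,\qquad R=x^\perp\cdot\nabla .$$
Then $K=X_G$. The bracket is antisymmetric and invariant under Hamiltonian flows. If $\nabla\psi=-\Omega x$, then $\{\psi,f\}=\Omega Rf$. We write $B_r$ for the closed disc of radius $r$ about $0$. Throughout, $k=60$.

## 2. A smooth vortex in a slowly varying field

Let $\Theta$ be the multiple of $\exp(-1/(1-|x|^2))\mathbf 1_{|x|<1}$ with integral $1$. Define smooth radial functions $W,\Omega_0$ by
$$\nabla\Theta=-Wx,\qquad\nabla(G*\Theta)=-\Omega_0x .$$
Then $W>0$ for $|x|<1$. Apart from $\Theta$, the notation of this section is local.

**Proposition 2.** *Given constants $(C_m)_{m\ge0}$, there are $\delta_0,C>0$ with the following property. Let $\delta\le\delta_0$, $\delta^{-1}\le T\le\delta^{-2}$ and $T'\le T$. Let $V$ be smooth on $(-\infty,T']\times B_4$ and zero for $t\le0$, with*
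$$\|\partial_t^jV\|_{C^m}\le C_m\delta^{1+j}\qquad(0\le j\le k,\ m\ge0).$$
*Let $\theta$ be a smooth solution on $[0,T']$, supported in $B_2$, of*
$$\partial_t\theta+\{G*\theta+V+b(t)\cdot x,\theta\}=0,\qquad b=-\int\theta\nabla V,\qquad\theta(0)=\Theta.\tag{2}$$
*Then $\operatorname{supp}\theta\subset B_{3/2}$ and $\|\theta\|_{H^6}\le C$. Moreover, for every smooth $\varphi(x)$,*
$$\Big|\frac{d^j}{dt^j}\int\varphi\theta\Big|\le CT\delta^{j+1}\|\varphi\|_{C^k(B_2)}\qquad(1\le j\le k).\tag{3}$$

The term $b$ keeps $\int x\theta=0$. Estimate (3) returns as many time derivatives as were assumed on $V$, which will let us couple many vortices.

Let $\mathcal H$ be the subspace of $L^2(W\,dx)$ of functions with zero angular mean. Put $\mathcal Lf=\Omega_0f-G*(Wf)$.

**Lemma 3.** *We have $\Omega_0>0$, $\mathcal Lx_1=\mathcal Lx_2=0$, and*
$$\|f\|_W^2\lesssim\langle\mathcal Lf,f\rangle_W+\Big|\int xWf\Big|^2\qquad(f\in\mathcal H).\tag{4}$$
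*Given $F\in C^\infty(B_2)$ with zero angular mean and $\mathbf m\in\mathbb R^2$, there are a smooth $\chi$ supported in $B_3$ and $c\in\mathbb R^2$ with*
$$-\mathcal LR\chi+c\cdot x=F\ \text{ on }B_2,\qquad\int xWR\chi=\mathbf m.$$
*They depend linearly and continuously on $(F,\mathbf m)$ in the $C^\infty$ topology.*

*Proof.* Differentiating $G*\Theta$ gives $G*(Wx_i)=\Omega_0x_i$. Next,
$$G(x)=c_\alpha\int_0^\infty(e^{-t|x|^2}-e^{-t})t^{\alpha/2-1}dt,\qquad c_\alpha>0 .$$
So on the angular mode $m\neq0$, convolution with $G$ has the following kernel with respect to $r'dr'$:
$$g_m(r,r')=2\pi c_\alpha\int_0^\infty e^{-t(r^2+r'^2)}I_{|m|}(2trr')\,t^{\alpha/2-1}dt .$$
The modified Bessel functions satisfy $I_1>I_2>\dots>0$ on $(0,\infty)$. Hence $0<g_m<g_1$ for $|m|\ge2$ and $r\ne r'$. Also
$$r\Omega_0(r)=\int g_1(r,r')W(r')r'^2dr'>0\quad(r>0),\qquad \Omega_0(0)=\tfrac12\int W|x|^{-\alpha}>0 .$$
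Combine the first identity with $2|f(r)f(r')|\le|f(r)|^2r'/r+|f(r')|^2r/r'$. This shows that $\mathcal L\ge0$ on each mode, with equality only if $|m|=1$ and $f$ is proportional to $r$.

The operator $f\mapsto G*(Wf)$ is compact on $\mathcal H$. So $\mathcal L$ is a nonnegative self-adjoint Fredholm operator with kernel $\operatorname{span}(x_1,x_2)$. This gives (4).

Choose $c$ so that $c\cdot x-F$ is orthogonal to the kernel, and solve $\mathcal Lf=c\cdot x-F$ with $\int xWf=\mathbf m$. The formula $f=\Omega_0^{-1}(G*(Wf)+c\cdot x-F)$ extends $f$ to $B_2$. It also gives estimates in every $H^m(B_2)$, because $G*$ gains a derivative. Finally, $\chi(x)=\frac1{2\pi}\int_0^{2\pi}s f(e^{is}x)\,ds$ solves $R\chi=f$. Extend $\chi$ by a linear extension operator and cut it off. ∎

### Proof of Proposition 2

**Step 1: normal form.** Write $F\in S^p$ if $F=0$ for $t\le0$ and
$$\|\partial_t^jF\|_{C^m}\lesssim_{j,m}\delta^{\min(p+j,\,k+1)}\qquad\text{for all }j,m\ge0.$$
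For $p\ge1$ we have $\partial_tS^p\subset S^{p+1}$ and $S^1\cdot S^p\subset S^{p+1}$. Call $F$ *negligible* if $\|\partial_t^jF\|_{C^m}\lesssim_m\delta^{k+1}$ for $j\le k$ and all $m$.

Let $V^\flat(t)=\int\varrho(s)V(t-s)\,ds$, where $\varrho\in C_c^\infty(0,1)$ has integral $1$ and vanishing moments of orders $1,\dots,k$. Then $V^\flat\in S^1$, and $V-V^\flat$ is negligible by Taylor's formula.

Given $\chi(t,x)$ supported in $B_3$, let $\Phi^s$ be the flow of $X_{\chi(t,\cdot)}$ at frozen $t$, and put $\Phi=\Phi^1$. By variation of constants, $\partial_t\Phi=X_P\circ\Phi$, where $P\circ\Phi=\int_0^1\partial_t\chi\circ\Phi^s\,ds$. Therefore, for any $H$,
$$(\partial_t\theta+\{H,\theta\})\circ\Phi=\partial_t(\theta\circ\Phi)+\{(H-P)\circ\Phi,\theta\circ\Phi\}.\tag{5}$$
Put $G_\Phi f(x)=\int G(\Phi(x)-\Phi(x'))f(x')\,dx'$. For $c(t)\in\mathbb R^2$ define
$$h=G_\Phi\Theta+(V^\flat+c\cdot x-P)\circ\Phi,\qquad\mathcal N(\chi,c)=\Big(\Pi h|_{B_2},\ \int\Phi\,\Theta\Big),$$
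where $\Pi$ removes the angular mean.

We have $G_\Phi\Theta=(G*(\Theta\circ\Phi^{-1}))\circ\Phi$. So $\mathcal N$ is a smooth function of $(\chi,\partial_t\chi,c,V^\flat)$, and each of its derivatives is bounded in each $C^m$ in terms of finitely many $C^{m'}$ norms. To first order, $\Theta\circ\Phi^{-1}=\Theta+WR\chi$ and $G_\Phi\Theta=G*\Theta-\mathcal LR\chi$. For $(\chi,c)\in S^1$ and $(\chi',c')\in S^p$, Taylor's formula thus gives
$$\mathcal N(\chi+\chi',c+c')-\mathcal N(\chi,c)-\Big(-\mathcal LR\chi'+c'\cdot x,\ \int xWR\chi'\Big)\in S^{p+1}.$$
Start from $\mathcal N(0,0)\in S^1$ and apply Lemma 3 $k$ times. We obtain $(\chi,c)\in S^1$ with $\mathcal N(\chi,c)\in S^{k+1}$.

Define the radial function $\Omega$ on $B_2$ by $\nabla(h-\Pi h)=-\Omega x$. Then $\Omega-\Omega_0$ and $\Phi-\mathrm{id}$ belong to $S^1$.

By (5), $\theta_a=\Theta\circ\Phi^{-1}$ solves the equation in (2), with $c$ in place of $b$, up to a negligible error. Multiply that equation by $x$ and integrate. Since $\int x\theta_a\in S^{k+1}$, we find that $c+\int\theta_a\nabla V$ is negligible.

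Write $\theta\circ\Phi=\Theta+w$ and $D=\partial_t+\Omega R$. Then $w(0)=0$, and (5) gives
$$Dw=WR\psi-\{\psi,w\},\qquad\psi=G_\Phi w+\beta\cdot\Phi+E,\qquad\beta=-\int(\nabla V\circ\Phi)\,w,\tag{6}$$
with $E$ negligible. Also $\int\Phi w=-\int\Phi\Theta=O(\delta^{k+1})$.

**Step 2: the bootstrap.** Put $\sigma=\delta^2$, $s=k+6$, $\epsilon=T\delta^{k+1}\le\delta^{k-1}$, and
$$\|f\|_{(m)}=\sum_{a+b\le m}\sigma^{2a+b}\|\nabla^aR^bf\|_2 .$$
The Leibniz rule and $H^2\subset L^\infty$ give $\|f\nabla g\|_{(m-1)}\lesssim\sigma^{-6}\|f\|_{(m)}\|g\|_{(m)}$ for $m\ge6$.

We work on a time interval on which $\operatorname{supp}w\subset B_{5/4}$ and $\|w\|_{(s)}\le\delta^{k-2}$, and we improve both bounds.

Let $\zeta$ be a cutoff supported inside $B_2$ and equal to $1$ on $B_{7/4}$. We use the standard pseudodifferential calculus, including its invariance under diffeomorphisms [14, §18.1]. The operator $\zeta G_\Phi\zeta$ and all its time derivatives form bounded families of order $\alpha-2\le-1$.

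Call a family of order $0$, with kernel supported in $\operatorname{supp}\zeta\times\operatorname{supp}\zeta$, *admissible* if it and its time derivatives are bounded families. Admissible operators are bounded on $L^2$, and their commutators with $\partial_i$, $R$ and $D$ are admissible. Hence they are bounded for each norm $\|\cdot\|_{(m)}$.

In particular, $v=\zeta X_\psi$ satisfies $\|v\|_{(s)}\lesssim\|w\|_{(s)}+\delta^{k+1}$. The function $\Theta+w$ is transported by $\Omega x^\perp+v$, and $T\|v\|_\infty\le\delta$. So $\operatorname{supp}w\subset B_{1+\delta}$.

**Step 3: the $L^2$ estimate.** Split $w=w_1+Wf$, where
$$Dw_1=-\{\psi,w\},\qquad Df=R\psi,\qquad w_1(0)=f(0)=0.$$
Then $f\in\mathcal H$ and $\|w_1\|_2\lesssim T\sigma^{-6}\delta^{2k-4}\le\delta^{k+1}$.

The operator $\mathcal L_tf=\Omega f-G_\Phi(Wf)$ is symmetric on $L^2(W\,dx)$. The kernels of $G_\Phi-G*$ and $\partial_tG_\Phi$ are $O(\delta|x-x'|^{-\alpha})$ and $O(\delta^2|x-x'|^{-\alpha})$. Hence $\|\mathcal L_t-\mathcal L\|\lesssim\delta$ and $\|\partial_t\mathcal L_t\|\lesssim\delta^2$. We have
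$$\partial_tf=-R\mathcal L_tf+R(G_\Phi w_1+E)+R(\beta\cdot\Phi).$$
Pair this with $\mathcal L_tf$ in $L^2(W\,dx)$.

* The first term gives zero, because $W$ is radial.
* The second gives $O(\delta^{k+1}\|f\|_W)$.
* The third gives $O(\delta^2\|f\|_W^2+\delta^{k+1}\|f\|_W)$. Indeed $R(\beta\cdot\Phi)=\beta\cdot x^\perp+O(\delta|\beta|)$, $\mathcal L(\beta\cdot x^\perp)=0$ and $|\beta|\lesssim\delta\|w\|_2$.

Since $\delta^2\le1/T$, it follows that
$$\tfrac d{dt}\langle\mathcal L_tf,f\rangle_W\lesssim T^{-1}(\|f\|_W^2+\epsilon^2).$$
The bound on $\int\Phi w$ gives $|\int xWf|\lesssim\delta\|f\|_W+\delta^{k+1}$. By (4), $\|f\|_W^2\lesssim\langle\mathcal L_tf,f\rangle_W+C\epsilon^2$. Gronwall's lemma now gives $\|w\|_2\lesssim\epsilon$.

**Step 4: higher derivatives.** Write (6) as
$$Dw=\mathcal Aw+WR(\beta\cdot\Phi+E)-v\cdot\nabla w,\qquad\mathcal A=WR\,\zeta G_\Phi\zeta .\tag{7}$$
The operator $\mathcal A$ is admissible. Since $WR$ is skew-adjoint, $\mathcal A+\mathcal A^*=[WR,\zeta G_\Phi\zeta]$ has order $-1$.

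Let $F=\nabla^aR^bw$ with $1\le a+b\le s$. Apply $\nabla^aR^b$ to (7) and pair with $F$. We claim that
$$\sigma^{2a+b}\tfrac d{dt}\|F\|_2\lesssim\sigma(\|w\|_{(s)}+\epsilon).\tag{8}$$
Any term $\|\nabla^{a'}R^{b'}w\|_2$ with $a'+b'\le s$ and $2a'+b'<2a+b$ contributes acceptably. Call such terms *lower*.

*Transport.* The field $R$ commutes with $D$. Rotation invariance gives $\nabla^ag:\nabla^aRg=\frac12R|\nabla^ag|^2$, whose integral against $\Omega$ vanishes. The remaining terms contain $\nabla^{a'}R^{b+1}w$ with $a'<a$, and are lower.

*The operator $\mathcal A$.* Commutators give lower terms. Also $|\langle\mathcal AF,F\rangle|\lesssim\|F\|_{H^{-1}}\|F\|_2$. The norm $\|F\|_{H^{-1}}$ is controlled by $\|\nabla^{a-1}R^bw\|_2$ if $a\ge1$, and by $\|R^{b-1}w\|_2$ if $a=0$. Both are lower.

*The source.* It is $O(\epsilon)$ in every $C^m$, and $\sigma^{2a+b}\le\sigma$.

*The nonlinearity.* The term $v\cdot\nabla F$ gives zero, since $\operatorname{div}v=0$ near $\operatorname{supp}w$. Every other term is a product of a derivative of $v$ and a derivative of $w$. Each factor has order at most $s$, the total order is at most $s+1$, and the total weight is at most $2a+b+2$. Put the factor of lower order in $L^\infty$. The contribution is $O(\sigma^{-6}\|v\|_{(s)}\|w\|_{(s)})=O(\sigma\|w\|_{(s)})$.

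This proves (8). Since $\sigma T\le1$, Step 3 and Gronwall's lemma give $\|w\|_{(s)}\lesssim\epsilon$. The bootstrap closes. In particular $\|w\|_{H^6}\lesssim\sigma^{-12}\epsilon\le1$, which gives the support and $H^6$ statements.

**Step 5: time derivatives.** We show by induction that $\|D^jw\|_{(s-j)}\lesssim\epsilon$ for $j\le k$. Suppose this holds up to some $j<k$, and apply $D^j$ to (7).

The first term becomes a sum of admissible operators applied to $D^iw$, $i\le j$. The second is $O(\epsilon)$, because $\partial_t^i\beta=-\int D^i((\nabla V\circ\Phi)w)$. The third is $O(\sigma^{-6}\epsilon^2)=O(\epsilon)$ in $\|\cdot\|_{(s-j-1)}$. Here we use that $D$ is a derivation and that its iterated commutators with $\nabla$ are spatial vector fields with bounded smooth coefficients. This completes the induction.

Finally,
$$\frac{d^j}{dt^j}\int\varphi\theta=\frac{d^j}{dt^j}\int(\varphi\circ\Phi)\Theta+\int D^j\big((\varphi\circ\Phi)w\big)=O(\delta^{j+1}+\epsilon)\|\varphi\|_{C^k}$$
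for $1\le j\le k$. This is (3). ∎

## 3. The unstable three-vortex configuration

As in [10], take intensities $a_1=a_2=1$ and $a_3=-\gamma$, with $\gamma=2^{-1-\alpha}$. Put $A=2-\gamma$. The *shape* of a configuration is $y=(p,q)$, where
$$p=\tfrac12(z_1-z_2),\qquad q=z_3-\tfrac12(z_1+z_2).$$
The positions relative to the centre $A^{-1}\sum a_hz_h$ are $Z_{1,2}(y)=\pm p+\gamma q/A$ and $Z_3(y)=2q/A$. The second moment is
$$Q(y)=\sum_ha_hZ_h\otimes Z_h=2\,p\otimes p-\tfrac{2\gamma}A\,q\otimes q .$$
The system $\dot z_h=\sum_{h'\ne h}a_{h'}K(z_h-z_{h'})$ reduces to $y'=f(y)$, namely
$$p'=\tfrac\gamma2\big(2K(p)-K(p-q)-K(p+q)\big),\qquad q'=\tfrac A2\big(K(p+q)-K(p-q)\big).$$

Let $H=G(p-q)+G(p+q)-2G(p)$. Then $p'=\frac\gamma2\nabla_p^\perp H$ and $q'=-\frac A2\nabla^\perp_qH$. So $H$ is conserved. By rotation invariance, so is $I=A|p|^2-\gamma|q|^2=\frac A2\operatorname{tr}Q$.

The shape $y_*=(e_1,0)$ is an equilibrium, with linearization $p'=0$, $q'=-A(q_2,(1+\alpha)q_1)$. The nonzero eigenvalues are $\pm\Lambda$, where $\Lambda=A\sqrt{1+\alpha}$, with eigenvectors $v_\pm=(1,\mp\sqrt{1+\alpha})$. Write $q=q^+v_++q^-v_-$, and use the norm $|y|=\max(|p|,|q^+|,|q^-|)$.

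**Lemma 4.** *The level set $\Sigma=\{H=0,\ I=A\}$ through $y_*$ is a compact set of collision-free shapes.*

*Proof.* On $\Sigma$ we have $|p|\ge1$. The complex ratio $\zeta=q/p$ satisfies $G(1-\zeta)+G(1+\zeta)=0$, so it stays away from $\pm1$. For $|\zeta|\ge5/3$, the bound $G(x)\le|x|^{-1}-1$ and convexity in $\cos\arg\zeta$ give
$$G(1-\zeta)+G(1+\zeta)\le\frac1{|\zeta|-1}+\frac1{|\zeta|+1}-2<0.$$
Hence $|\zeta|^2\le25/9<3\le A/\gamma$ on $\Sigma$. The equation $I=A$ then bounds $|p|$. ∎

Fix a compact collision-free neighbourhood $\mathcal Y$ of $\Sigma$. On $\partial\mathcal Y$, the function $|H|+|I-A|$ has a positive lower bound. Let $C_f$ be a Lipschitz constant of $f$ on $\mathcal Y$.

For small $\lambda>0$ put
$$L=L(\lambda)=\frac{100}\Lambda\log\frac1\lambda .$$
Fix $\tau_0\in[0,1]$. A *$\lambda$-orbit* is a Lipschitz path $y:[-\tau_0,2L]\to\mathcal Y$ with
$$|y'-f(y)|\le\lambda^3,\qquad y(-\tau_0)=(e_1,\xi v_+),\qquad|\xi|\le\lambda .$$
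Its *exit time* $\tau_e$ is the first time at which $|q^+|=\bar q$, or $\infty$ if there is none. The constant $\bar q$ is fixed by the next lemma. Put $\tau_1=\min(\tau_e,2L)$.

**Lemma 5.** *For a small fixed $\bar q>0$ and all small $\lambda$, every $\lambda$-orbit satisfies*
$$|y(\tau)-y_*|\lesssim e^{-\Lambda(\tau_1-\tau)/2}+\lambda^3L\qquad(\tau\le\tau_1).\tag{9}$$
*In particular, $|y(\tau)-y_*|\lesssim\lambda^3L$ for $\tau\le\tau_1-L/2$. Exits are transversal. If $\xi=\pm\lambda$, then $\tau_e\le L$ and $q^+(\tau_e)=\pm\bar q$.*

*Proof.* The $p$-component of $f$ is $O(|q|^2)$. The $q$-component differs from its linearization by $O(|q||y-y_*|)$. Put $h_0=8\lambda^3/\Lambda$. In a small fixed neighbourhood of $y_*$,
$$|(q^\pm)'\mp\Lambda q^\pm|\le\tfrac\Lambda8(|q^+|+|q^-|+h_0).$$
So the condition $|q^-|\le\max(|q^+|,h_0)$ is preserved there, and $|q^+|'\ge\frac\Lambda2|q^+|$ whenever $|q^+|\ge h_0$.

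Suppose the orbit stays in this neighbourhood up to a time $\tau_2\le\tau_1$. Then for $\tau\le\tau_2$,
$$|q(\tau)|\lesssim h_0+\bar q e^{-\Lambda(\tau_2-\tau)/2},\qquad|p(\tau)-e_1|\lesssim\bar q^2e^{-\Lambda(\tau_2-\tau)}+\lambda^3L.$$
For small $\bar q$ the orbit therefore cannot leave the neighbourhood before $\tau_1$. All the assertions follow. ∎

The next lemma says that an exiting configuration emits a signal that does not cancel.

**Lemma 6.** *There are a unit vector $\mathbf e$ and a number $M\ge10$, with $M^3\ge1000\,C_f/\Lambda$, such that the following holds. Put $\nu=\Lambda/M^3$. For a symmetric matrix $B$, let $\mathcal B(B)$ be the $v_+$-coordinate of $(B:\nabla^2)\partial_1^2K(-\mathbf e)$. Then, for small $\lambda$, every $\lambda$-orbit with $\tau_e\le L$ satisfies*
$$\Big|\int_0^{3L/2}e^{-\nu\tau}\mathcal B\big(Q(y(\tau))-Q(y_*)\big)d\tau\Big|\gtrsim e^{-\nu L}\ge\lambda^{1/10}.$$

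*Proof.* By the unstable manifold theorem [13, Ch. IX], there are, up to time shifts, exactly two nonconstant solutions of $y'=f(y)$ that converge exponentially to $y_*$ as $\tau\to-\infty$. They are tangent to $\pm(0,v_+)$ and are exchanged by $q\mapsto-q$. They lie in $\Sigma$, so they are global. Both give the same bounded traceless function $Q^u(\tau)=Q(y(\tau))-Q(y_*)$, which is $O(e^{\Lambda\tau/2})$ as $\tau\to-\infty$.

We have $Q^u\not\equiv0$. Indeed, $Q(y)=2e_1\otimes e_1$ forces $p$ and $q$ to be parallel to $e_1$, and $v_+$ is not.

The transform $B(\nu)=\int_{\mathbb R}e^{-\nu\tau}Q^u\,d\tau$ is holomorphic for $0<\operatorname{Re}\nu<\Lambda/2$. By Fourier uniqueness it is not identically zero. Choose $M$ satisfying the stated bounds with $B=B(\Lambda/M^3)\ne0$.

Now $\mathcal B(B)=P(\nabla)G(-\mathbf e)$, where $P(\omega)$ is a nonzero linear form times $\omega_1^2(B\omega\cdot\omega)$. As $B$ is traceless, $P$ is a product of real linear forms. Suppose $P(\nabla)G$ vanished on the unit circle. By homogeneity it would be supported at $0$, so its Fourier transform, a nonzero multiple of $P(\omega)|\omega|^{\alpha-2}$, would be a polynomial. This is impossible for $0<\alpha\le1$. It is also impossible for $\alpha=0$, since $|\omega|^2$ does not divide $P$. So we can choose $\mathbf e$ with $\mathcal B(B)\neq0$.

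Take any sequence of $\lambda$-orbits with $\lambda\to0$ and $\tau_e\le L$. Then $\tau_e\to\infty$. Along a subsequence, $y(\tau_e+\cdot)$ converges locally uniformly to a solution with $|q^+(0)|=\bar q$. By (9), the limit is one of the two solutions above, shifted by some time $s_0$.

Multiply the integral in the statement by $e^{\nu\tau_e}\le\lambda^{-1/10}$. By (9) and boundedness of $Q$ on $\mathcal Y$, the contribution of large $|\tau-\tau_e|$ is uniformly small. So the product converges to $e^{\nu s_0}\mathcal B(B)\ne0$. Since the sequence was arbitrary, the lower bound follows. ∎

## 4. Finitely many scales

From now on, implicit constants may depend on the objects fixed above. They do not depend on time, or on the parameters $n_0,n,N,\xi$ below. We take $n_0$ large. For $n\ge n_0$ put
$$\lambda_n=M^{-n},\qquad\mu_n=\lambda_n^{-3},\qquad d_n=M^{-7n(n-1)/2},$$
$$r_n=\lambda_n^2d_n,\qquad\rho_n=\lambda_n^{120}r_n,\qquad\Gamma_n=\mu_nr_n^{2+\alpha}.$$
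Level $n$ will be a cluster of three blobs of radius $\rho_n$. The cluster has size $r_n$, evolves at rate $\mu_n$, and lies at distance about $d_n$ from all later levels.

We have $d_{n+1}=\lambda_n^7d_n$ and $\Gamma_nd_n^{-2-\alpha}=\lambda_n^{1+2\alpha}$. Hence, for large $n_0$,
$$\Gamma_m\,d_{\min(m,n)}^{-2-\alpha}\big(\mu_{\max(m,n)}/\mu_n\big)^k\le\lambda_m\qquad(m,n\ge n_0).\tag{10}$$

Fix $N>n_0$. The blob $\theta_i$, where $i=(n,h)$ with $n_0\le n\le N$ and $1\le h\le3$, has mass $a_h\Gamma_n$ and centre of mass $z_i$. Define its profile $\vartheta_i$, the cluster centre $c_n$, the shape $y_n=(p_n,q_n)$ and, for $n<N$, the link $x_n$ by
$$\theta_i=\frac{a_h\Gamma_n}{\rho_n^2}\vartheta_i\Big(t,\frac{x-z_i}{\rho_n}\Big),\qquad z_i=c_n+r_nZ_h(y_n),\qquad c_{n+1}-c_n=d_nx_n .$$

To prepare the data, we switch the interactions on gradually during negative times. Let $\eta$ be smooth and nondecreasing, zero exactly on $(-\infty,-1]$, and equal to $1$ on $[-\frac12,\infty)$. Put $\eta_n(t)=\eta(\mu_nt)$. Then $\eta_n=1$ on the support of $\eta_{n+1}$. For $i$ of level $n$ we solve
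$$\partial_t\theta_i+\big(K*\theta_i+u_i+(1-\eta_n)\dot c_{n-1}\big)\cdot\nabla\theta_i=0,\qquad u_i=\sum_{i'=(m,h')\ne i}\eta_{\max(m,n)}K*\theta_{i'},\tag{11}$$
where $c_{n_0-1}=0$. Until time $-1/\mu_n$, level $n$ is carried rigidly with $c_{n-1}$ and does not affect earlier levels. **For $t\ge0$, the sum $\sum_i\theta_i$ solves the unforced equation (1).**

At $t=-1$ we take
$$\vartheta_i=\Theta,\qquad c_{n_0}=0,\qquad x_n=\mathbf e,\qquad y_n=(e_1,\xi_nv_+),\qquad|\xi_n|\le\lambda_n .$$

For $i$ of level $m$, put $K_i(t,X)=\int K(X-\rho_mx')\vartheta_i(t,x')\,dx'$. The field of level $m$ is
$$F_m(t,x)=\Gamma_m\sum_ha_hK_{(m,h)}(t,x-z_{(m,h)}).$$
For a vector field $F$, write $F^h=F(z_{(n,h)})$ and
$$\langle F\rangle_n=\frac1A\sum_ha_hF^h,\qquad[F]_n=\frac1{r_n}\Big(\frac{F^1-F^2}2,\ F^3-\frac{F^1+F^2}2\Big).$$

**Proposition 7.** *For large $n_0$ and all $N,\xi$, system (11) has a unique smooth solution on $[-1,1]$, depending continuously on $\xi$. For $0\le j\le k$ it satisfies:*

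**(a)** *$y_n\in\mathcal Y$ and $|x_n-\mathbf e|\le\frac12$.*

**(b)** *For $i$ of level $n$, $\operatorname{supp}\vartheta_i\subset B_2$ and $\|\vartheta_i\|_{H^6}\lesssim1$. For $|X|\gtrsim r_n$ and $l\ge0$,*
$$|\partial_t^j\nabla^l(K_i-K)(t,X)|\lesssim_l\lambda_n^{114}\mu_n^j|X|^{-1-\alpha-l}.\tag{12}$$

**(c)** *$|\partial_t^jx_n|+|\partial_t^jy_n|\lesssim\mu_n^j$.*

**(d)** *Up to remainders $O(\lambda_n^{111})$,*
$$\dot y_n=\eta_n\mu_nf(y_n)+\sum_{m\ne n}\eta_{\max(m,n)}[F_m]_n,\tag{13}$$
$$\dot x_n=\frac{\eta_{n+1}}{d_n}\Big(\sum_{m<n}\big(\langle F_m\rangle_{n+1}-\langle F_m\rangle_n\big)+\langle F_n\rangle_{n+1}-\sum_{m>n}\eta_m\langle F_m\rangle_n+\sum_{m>n+1}\eta_m\langle F_m\rangle_{n+1}\Big).\tag{14}$$

**(e)** *$|\dot x_n|+|\dot y_n-\eta_n\mu_nf(y_n)|\le\eta_n$.*

*Proof.* Let $\bar u_i=\int u_i(z_i+\rho_nx')\vartheta_i\,dx'$. Since $K$ is odd,
$$\dot z_i=\bar u_i+(1-\eta_n)\dot c_{n-1}.\tag{15}$$
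This determines $\dot c_n$ recursively from the state. While the supports are separated, all coupling terms in (11) are smoothing. The standard energy method [8, 18] therefore gives local existence, uniqueness and continuous dependence. It also gives smooth continuation as long as the supports stay separated and the $H^3$ norms stay bounded.

We bootstrap on (a), on $\operatorname{supp}\vartheta_i\subset B_2$, and on
$$\Big|\frac{d^j}{dt^j}\int\varphi\vartheta_i\Big|\le\mu_n^{j+2}\|\varphi\|_{C^k(B_2)}\qquad(0\le j\le k).\tag{16}$$
These hold strictly near $t=-1$, where nothing moves. Applying (16) to $\varphi=\nabla^lK(X-\rho_n\,\cdot)-\nabla^lK(X)$ gives (12), because $\mu_n^2\rho_n/r_n=\lambda_n^{114}$.

*The centres.* Write $F=O_n^J(B)$ if $|\partial_t^jF|\lesssim B\mu_n^j$ for $j\le J$. Suppose (c) holds up to order $J\le k$ for all levels. For $J=0$ this follows from (a).

Consider two blobs of levels $m$ and $n$. Their distance is comparable to $d_{\min(m,n)}$ if $m\ne n$, and to $r_n$ if $m=n$. Each time derivative of their relative position, of their kernels $K_i$, or of the switching factor costs at most a constant times $\mu_{\max(m,n)}$. The chain rule, (10) and (12) give
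$$(\nabla^lu_i)(t,z_i+\rho_nx')=O_n^J(\mu_nr_n^{1-l})\qquad(l\ge1,\ x'\in B_4).\tag{17}$$
Apply (16) and the Leibniz rule to $u_i(z_i+\rho_n\,\cdot)-u_i(z_i)$. This gives
$$\bar u_i-u_i(z_i)=O_n^J(\mu_n^3\rho_n)=O_n^J(\lambda_n^{111}r_n).$$
By (12), replacing $K_{i'}$ by $K$ within level $n$ causes an error of the same size.

Let $U_n=A^{-1}\sum_ha_h\bar u_{(n,h)}$. From (15) and $\eta_{n+1}(1-\eta_n)=0$ we get $d_n\dot x_n=U_{n+1}-\eta_{n+1}U_n$. The point-vortex interactions within a level cancel in $U_n$. This proves (13) and (14), with remainders of the form $\eta_nO_n^J(\lambda_n^{111})$.

Each contribution of $F_m$ to (13) or (14) is $\eta_nO_n^J(\lambda_m)$. To see this, write $[F_m]_n$, and for $m<n$ also $d_n^{-1}(\langle F_m\rangle_{n+1}-\langle F_m\rangle_n)$, as bounded combinations of averages of $\nabla F_m$ over segments. Then use (10). The other terms follow directly from (10) at the indices $n$ and $n+1$.

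Since $\sum_m\lambda_m\lesssim\lambda_{n_0}$, we obtain (e) for large $n_0$. We also obtain (c) at order $J+1$. By induction, (c) and (17) hold with $J=k$.

The same bounds show that $H(y_n)$, $I(y_n)-A$ and $x_n-\mathbf e$ remain $O(\lambda_{n_0})$. Hence $y_n$ cannot reach $\partial\mathcal Y$, and (a) holds strictly.

*The profiles.* Put $\omega_i=|a_h|\Gamma_n\rho_n^{-2-\alpha}$, and use the time $\omega_i(t+1)$. If $a_h>0$, then $\vartheta_i$ solves (2) with
$$X_V(x')=\frac{u_i(z_i+\rho_nx')-u_i(z_i)}{\rho_n\omega_i},\qquad V(0)=0 .$$
If $a_h<0$, the same holds after a reflection.

Take $\delta=\mu_n/\omega_i\le4\lambda_n^{240}$ and $T=2\omega_i=2\mu_n/\delta$. Then $\delta^{-1}\le T\le\delta^{-2}$. By (17), $V$ satisfies the hypotheses of Proposition 2, with constants independent of $i,n_0,N,\xi$.

That proposition gives $\operatorname{supp}\vartheta_i\subset B_{3/2}$ and the $H^6$ bound. For $j\ge1$ it gives (16) with $2C\mu_n^{j+1}$ in place of $\mu_n^{j+2}$, which is a strict improvement for large $n_0$. The case $j=0$ is trivial, as $\vartheta_i$ is a probability density. The bootstrap closes. ∎

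## 5. The cascade

Put $L_n=L(\lambda_n)$ and $t_n=L_n/\mu_n$. By (e), $y_n$ is a $\lambda_n$-orbit in its own time $\tau=\mu_n\int_0^t\eta_n$, with $\tau_0=\int_{-1}^0\eta$. For $t\ge-1/(2\mu_n)$ this time equals $\mu_nt$.

We use the Poincaré–Miranda theorem [16]: a continuous map from a box in $\mathbb R^d$ to $\mathbb R^d$ has a zero if each component has opposite signs on the corresponding pair of faces.

Let the $n$-th component be $q_n^+$ evaluated at its own stopping time $\min(\tau_e,2L_n)$. By Lemma 5, this is continuous in $\xi$ and equals $\pm\bar q$ when $\xi_n=\pm\lambda_n$. So there is a $\xi$ for which no level exits by its time $2L_n$. Call the corresponding solution *quiet*. It satisfies
$$|y_n-y_*|\lesssim\lambda_n^3L_n\qquad(t\le\tfrac32t_n,\ n_0\le n\le N).\tag{18}$$

The *triggered* solution, marked with tildes, is obtained by replacing $\xi_N$ by $\lambda_N$. Let $\Delta$ denote triggered minus quiet. Up to time $-1/\mu_N$, the two solutions have identical blobs at all levels below $N$, and identical links.

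**Proposition 8.** *For large $n_0$, every level $n\in[n_0,N]$ of the triggered solution exits by the physical time $t_n$.*

*Proof.* For $n=N$ this is Lemma 5. Suppose it holds for level $n+1$. Write $\lambda,\mu,L$ for $\lambda_n,\mu_n,L_n$, and put
$$g=\Gamma_{n+1}d_n^{-2-\alpha}\asymp\lambda^{15+9\alpha},\qquad\kappa=\frac g\mu\Big(\frac{r_{n+1}}{d_n}\Big)^2\asymp g\lambda^{21}\gtrsim\lambda^{45}.$$
We work on $\mathcal I=[-1/\mu_N,t_n]$. There $\eta_m=1$ for all $m\le n$, and $|\mathcal I|\le(L+1)/\mu$.

**Step 1: finite-core errors at levels $m\le n$.** If $m>n/2$, the remainders in (d) are $O(\lambda^{55})$. By (12), the blobs of level $m$ also satisfy
$$|\nabla^l\Delta K_i|\lesssim\lambda^{55}|X|^{-1-\alpha-l}.\tag{19}$$

If $m\le n/2$, we use instead that $\Delta K_i$, $\Delta x_m$ and $\Delta y_m$ vanish for $t\le-1/\mu_N$. Here $\mu_m|\mathcal I|\lesssim\lambda$. Taylor's formula of order $k$, with (12) and (c), gives (19) again, together with
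$$|\Delta x_m|+|\Delta y_m|\lesssim\lambda^{55}.\tag{20}$$

**Step 2: the field of the later levels.** Let $F^{\rm in}=\sum_{m>n}\eta_mF_m$. For $|X|\gtrsim d_n$, Taylor expansion gives
$$F^{\rm in}(c_{n+1}+X)=A\sum_{m>n}\eta_m\Gamma_m\,K(X)+\tfrac12\eta_{n+1}\Gamma_{n+1}r_{n+1}^2\big(Q(y_{n+1}):\nabla^2\big)K(X)+\mathcal R(X),\tag{21}$$
with $|\nabla^l\mathcal R|\lesssim\lambda^{21}\Gamma_{n+1}|X|^{-1-\alpha-l}$.

Indeed, the first-order term of level $n+1$ vanishes, since $\sum a_hZ_h=0$. Its third-order term has relative size $(r_{n+1}/d_n)^3\lesssim\lambda^{27}$. Moving the levels $m\ge n+2$ to $c_{n+1}$ costs $(\Gamma_{n+2}/\Gamma_{n+1})(d_{n+1}/d_n)\lesssim\lambda^{21}$. The errors (12) are smaller still.

**Step 3: feedback through the earlier levels.** Put
$$Y=|\Delta y_n|,\qquad U=g|\Delta x_n|+\max_{m<n}\big(|\Delta x_m|+|\Delta y_m|\big),$$
where an empty maximum is zero. Consider the equations for $y_m$ with $n/2<m\le n$, and for $x_m$ with $n/2<m<n$. We compare their interaction terms in the two solutions.

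* *Fields of levels $m'\le n$.* By (19), we may use the quiet kernels $K_i$ in both solutions, at cost $O(\lambda^{55})$. The contribution of $F_{m'}$ is then a function of $(y_l)_{l\le n}$ and $(x_l)_{l<n}$. The segment representation used above shows that it is Lipschitz in the maximum norm, with constant $O(\lambda_{m'})$.
* *The first term of (21).* Its coefficient is the same in both solutions. Its contribution is Lipschitz in $(x_l,y_l)_{l\le n}$, with constant $O(g)$.
* *The second term of (21).* It contributes $O(\mu\kappa)$. For fixed $Q$, its contribution is also Lipschitz with constant $O(g)$.
* *The remainder $\mathcal R$.* It contributes $O(g\lambda^{21})=O(\kappa)$.

Thus the interaction terms differ by $O(U+Y+\mu\kappa)$.

Next consider the equation for $x_n$. For $m\le n$, replacing $d_n^{-1}\langle F_m\rangle_{n+1}$ by $d_n^{-1}F_m(c_{n+1})$ costs $O(\lambda_m\lambda^{18})$. The last sum in (14) contributes $O(\lambda^{22})$. The other terms are treated as above. Since $g\lambda^{18}\asymp\mu\kappa$, we get $g|\Delta\dot x_n|\lesssim U+Y+\mu\kappa$.

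Together with (20), these estimates give
$$U(t)\le C\lambda^{55}+\int_{-1/\mu_N}^t\big((C_f\mu_{n-1}+C)U+CY+C\mu\kappa\big)dt' .$$
By the choice of $M$, $\exp(C_f\mu_{n-1}|\mathcal I|)\lesssim\lambda^{-1/10}$. Gronwall's lemma yields
$$U(t)\lesssim\lambda^{-1/5}\kappa+\sup_{t'\le t}Y(t').$$

In the equation for $y_n$ we now keep the second term of (21) explicit. In the time $\tau=\mu t$,
$$(\Delta y_n)'=f(\tilde y_n)-f(y_n)+S+O\Big(\lambda^{14/5}\kappa+\lambda^3\sup_{\tau'\le\tau}Y\Big),\tag{22}$$
where
$$S=\frac{\eta_{n+1}\Gamma_{n+1}r_{n+1}^2}{2\mu}\Big[(\Delta Q:\nabla^2)K(\cdot-c_{n+1})\Big]_n,\qquad\Delta Q=Q(\tilde y_{n+1})-Q(y_{n+1}).$$
The bracket is evaluated at the quiet positions, and $|S|\lesssim\kappa$.

By (18) and (e), $y_n-y_*$ and $x_n-\mathbf e$ are $O(\lambda^3L)$ on $\mathcal I$. At the shape $y_*$, the $q$-component of $[F]_n$ is $-\frac12r_n\partial_1^2F(c_n)+O(r_n^2\sup|\nabla^3F|)$. Hence the $q^+$-component of $S$ is
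$$S^+=-\tfrac14\kappa\lambda^2\eta_{n+1}\mathcal B(\Delta Q)+O(\kappa\lambda^3L).\tag{23}$$

**Step 4: amplification.** Suppose that $\tilde y_n$ has not exited by $\tau=L$. By Lemma 5, both $y_n$ and $\tilde y_n$ are within $O(\lambda^3L)$ of $y_*$ for $\tau\le L/2$. On that range,
$$f(\tilde y_n)-f(y_n)=Df(y_*)\Delta y_n+O(\lambda^3LY).$$
We have $\|e^{\tau Df(y_*)}\|\le e^{\Lambda\tau}$ for $\tau\ge0$, and $\lambda^3L^2\ll1$. So Duhamel's formula for (22) gives $Y\lesssim\kappa e^{\Lambda\tau}$. Inserting this bound and (23) in the $q^+$-component, we get
$$e^{-\Lambda L/2}\Delta q_n^+(L/2)=-\tfrac14\kappa\lambda^2J+O(\kappa\lambda^{5/2}),\qquad J=\int_{-\mu/\mu_N}^{L/2}e^{-\Lambda\tau}\eta_{n+1}\mathcal B(\Delta Q)\,d\tau .$$

Substitute $s=M^3\tau=\mu_{n+1}t$, so that the weight becomes $e^{-\nu s}$. The upper limit $M^3L/2$ exceeds $\frac32L_{n+1}$. There are three ranges.

* For $-1\le s\le0$, both shapes of level $n+1$ are within $O(\lambda)$ of $y_*$. This range contributes $O(\lambda)$.
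* For $0\le s\le\frac32L_{n+1}$, (18) lets us replace $Q(y_{n+1})$ by $Q(y_*)$, at cost $O(\lambda)$. Lemma 6 applies to $\tilde y_{n+1}$ by the induction hypothesis.
* The remaining range contributes $O(e^{-3\nu L_{n+1}/2})$.

Therefore $|J|\gtrsim e^{-\nu L_{n+1}}\gtrsim\lambda^{1/10}$. Since $e^{\Lambda L/2}=\lambda^{-50}$,
$$|\Delta q_n^+(L/2)|\gtrsim\lambda^{-50}\kappa\lambda^{21/10}\gtrsim\lambda^{-2}.$$
For large $n_0$ this contradicts $|\Delta q_n^+|\le2\bar q$. The induction carries no constant from one level to the next, so a single $n_0$ works for all $n$ and $N$. ∎

## 6. Proof of Theorem 1

Fix $n_0$ as above.

**Compactness.** Take any sequence of solutions from Proposition 7 with $N\to\infty$. By (e) and (15), the centres $z_i$ are uniformly bounded and uniformly Lipschitz.

The usual energy inequality for (2) is
$$\tfrac d{dt}\|\vartheta_i\|_{H^m}\lesssim_m\big(\|\vartheta_i\|_{H^3}+\|V\|_{C^{m+1}}\big)\|\vartheta_i\|_{H^m}.$$
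So each fixed blob is bounded in every $H^m$, uniformly in $N$, and so is its time derivative. Along a diagonal subsequence, every blob converges in $C([-1,1];H^m)$ for all $m$.

Let $0\le s<\alpha+2/p$, so that $s<3$. By (b) and scaling, a blob of level $n$ satisfies
$$\|\theta_i(t)\|_{W^{s,p}}\lesssim\Gamma_n\rho_n^{-2+2/p-s}\le M^{363n}\,M^{-\frac72n(n-1)(\alpha+2/p-s)} .$$
This bound is summable in $n$ and independent of $N$ and $t$. Hence the sums $\theta^N=\sum_i\theta_i$ converge in $C([0,1];W^{s,p})$ to a function $\theta$. All supports lie in a fixed ball.

In particular, $\theta^N\to\theta$ in $C_tL^2$ and $K*\theta^N\to K*\theta$ in $C_tL^2_{\rm loc}$. Each $\theta^N$ is a smooth solution of (1) on $[0,1]$, so $\theta$ solves (1). This proves properties 1 and 2.

The limit blobs accumulate only at $c_\infty(t)=\lim_n c_n(t)$, which is Lipschitz in $t$. Away from this point, $\theta$ is locally a finite sum of smooth blobs, and $u$ is smooth in $x$. This proves property 3.

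**A common datum.** Fix a subsequence along which the quiet solutions converge, and let $\theta_0$ be the value of their limit at $t=0$.

For each $N$ in this subsequence, replace $\xi_N$ by any value in $[-\lambda_N,\lambda_N]$, and pass to a further convergent subsequence. The blobs of level below $N$ are unchanged for $t\le-1/\mu_N$. So every limit blob agrees with the quiet limit blob for $t<0$, and by continuity at $t=0$. All these limits therefore solve (1) with the same datum $\theta_0$.

**The solutions are distinct.** Each limit blob is transported by $u$, which is smooth near its support. So if two limit solutions agree on $[0,t]$, then their blobs, and hence their shapes $y_n$, agree on $[0,t]$.

Put $m_n=\max_{[0,t_n]}|q_n^+|$. By (18), the quiet solutions have $m_n\le\bar q/2$. By Proposition 8, the triggered solutions have $m_n\ge\bar q$, since exit times are positive for large $n_0$. Both inequalities pass to the limit for every $n$. As $t_n\to0$, the quiet and triggered limits do not agree on any interval $[0,t]$ with $t>0$.

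Finally, $m_{n_0}$ depends continuously on $\xi_N$. Given $v\in[\bar q/2,\bar q]$, we can therefore choose, for every $N$, a value of $\xi_N$ with $m_{n_0}=v$. A subsequential limit is a solution with datum $\theta_0$ and $m_{n_0}=v$. Different values of $v$ give different solutions. ∎
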